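# Dynamical incoherence in the isotopy class of an Anosov automorphism

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge4$ we construct a $C^1$-open set of partially hyperbolic diffeomorphisms of $\mathbb T^d$ that are isotopic to an Anosov automorphism and whose one-dimensional center bundle is tangent to no foliation. They have quasi-isometric strong foliations and no compact center-stable or center-unstable submanifold. This answers a question of Fisher, Potrie and Sambarino in the negative, and shows that Brin's coherence criterion fails for pointwise partial hyperbolicity. For one-dimensional center and hyperbolic linear part, we prove that the criterion does hold if the map is chain recurrent or its linear part is irreducible. On $\mathbb T^4$ we determine exactly the hyperbolic homotopy classes in which it fails.

## 1. Introduction

A $C^1$ diffeomorphism $f$ of a closed manifold is *partially hyperbolic* if there are an invariant splitting $E^s\oplus E^c\oplus E^u$ into nonzero continuous bundles and an $n\ge1$ such that
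$$\|Df^nv^s\|<\|Df^nv^c\|<\|Df^nv^u\|,\qquad \|Df^nv^s\|<1<\|Df^nv^u\|$$
for unit vectors $v^\sigma\in E^\sigma$ based at the same point. One can take $n=1$ in a suitable metric [Go]. The map is *absolutely* partially hyperbolic if the vectors may be based at different points.

The map is *dynamically coherent* if $E^{cs}=E^s\oplus E^c$ and $E^{cu}=E^c\oplus E^u$ are tangent to invariant foliations. Foliations are continuous with $C^1$ leaves. A leaf or submanifold is *tangent* to a bundle if its tangent spaces equal that bundle.

Let $d_W$ be the distance along the leaves of a foliation of $\mathbb T^d$ lifted to $\mathbb R^d$. The foliation is *quasi-isometric* if $d_W(x,y)\le C|x-y|+C$. It is *uniformly proper* if, more generally, $d_W(x,y)$ is bounded by an increasing function of $|x-y|$.

For a hyperbolic $L\in GL(d,\mathbb Z)$, we write $S$ and $U$ for its stable and unstable subspaces. We call $L$ *reducible* if its characteristic polynomial is reducible over $\mathbb Q$.

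### Previous results

Rodriguez Hertz, Rodriguez Hertz and Ures [RRU] found the first incoherent examples with one-dimensional center. These form an open set on $\mathbb T^3$. They have an attracting torus tangent to $E^{cu}$, and their linear part has the eigenvalue $1$. Hammerlindl [Ha] extended the construction of such tori to higher dimensions; see [UY] for recent work.

Bonatti, Gogolev, Hammerlindl and Potrie [BGHP] constructed robustly incoherent, stably ergodic, absolutely partially hyperbolic examples on unit tangent bundles of hyperbolic surfaces. Hall and Hammerlindl [HH] constructed incoherent *non-invertible* maps of $\mathbb T^2$ homotopic to expanding maps.

In the homotopy class of an Anosov automorphism, the known theorems give coherence:

- On $\mathbb T^3$, incoherence requires a torus tangent to $E^{cs}$ or $E^{cu}$. Every partially hyperbolic diffeomorphism of $\mathbb T^3$ isotopic to an Anosov automorphism is coherent (Potrie [Po]).
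- On $\mathbb T^d$, a diffeomorphism joined to an Anosov automorphism by a path of partially hyperbolic diffeomorphisms is coherent (Fisher, Potrie and Sambarino [FPS]).
- On any closed manifold, an *absolutely* partially hyperbolic diffeomorphism with quasi-isometric strong foliations is coherent (Brin [Br]).

See [Hu, §2.1] for a recent account of the first two results. We know of no earlier proof of incoherence in a hyperbolic homotopy class on a torus, and of no earlier incoherent diffeomorphism shown to have quasi-isometric strong foliations.

### New results

**Theorem A.** *Let $L\in GL(d,\mathbb Z)$ be hyperbolic and reducible. Assume that $\dim S=2$ and that $L^2|_S$ is not a scalar. Then there are a $C^\infty$ diffeomorphism $F$ isotopic to $L$ and a $C^1$-neighborhood $\mathcal U$ of $F$ such that every $f\in\mathcal U$ has the following properties.*

1. *It is partially hyperbolic with $\dim E^s=\dim E^c=1$.*
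2. *No foliation, invariant or not, is tangent to $E^c$ or to $E^{cu}$.*
3. *No compact submanifold without boundary is tangent to $E^c$, $E^{cs}$ or $E^{cu}$.*
4. *Its strong foliations are uniformly proper. They are quasi-isometric for $f=F$, and for all $f\in\mathcal U$ if $\det(L|_S)>0$.*

Such matrices exist for every $d\ge4$. Take $L=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)\times B^{2k}$, where $k$ is large and $B^{-1}$ is the companion matrix of the Pisot polynomial $x^m-x^{m-1}-\dots-1$, with $m=d-2$. Here $\det(L|_S)>0$, so Brin's criterion fails on an open set. By [Po], no smaller torus carries an incoherent example isotopic to an Anosov automorphism.

This $L$ is itself partially hyperbolic, with bundles of the same dimensions as those of $F$. Question 1 of [FPS] asks whether every partially hyperbolic diffeomorphism isotopic to $L$ with these dimensions lies in the connected component of a coherent, center-fibered one. By [FPS, Theorem A], such components consist of coherent maps. **The answer is therefore negative for every $d\ge4$.**

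The next theorem shows that the reducibility of $L$ and the lack of recurrence in our examples are both forced.

**Theorem B.** *Let $f$ be a partially hyperbolic diffeomorphism of $\mathbb T^d$ with $\dim E^c=1$, homotopic to a hyperbolic $L$. Assume that its strong foliations are uniformly proper. If $L$ is irreducible, or if $f$ is chain recurrent (for instance transitive or volume preserving), then $f$ is dynamically coherent.*

**Theorem C.** *For a hyperbolic $L\in GL(4,\mathbb Z)$, the following are equivalent.*

- *$L$ is homotopic to a dynamically incoherent partially hyperbolic diffeomorphism with one-dimensional center and quasi-isometric strong foliations.*
- *$L$ is reducible and $L^2|_S$ is not a scalar.*

We do not decide whether Theorem B holds without uniform properness.

Several ideas come from earlier work. We use the skew-product series of [RRU], over Smale's derived-from-Anosov map [Sm] instead of a circle map. The resulting pattern of sheared gaps is an invertible analogue of that in [HH]. The use of level sets of the semiconjugacy and the openness argument for properness follow [Po, FPS]. Lemma 3(b) is a version of the saturation argument in [BBI].

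## 2. Center arcs and the semiconjugacy

In Sections 2 and 3, $f$ is partially hyperbolic with $\dim E^c=1$, is homotopic to a hyperbolic $L$, and has uniformly proper strong foliations. We work in $\mathbb R^d$ and use the same letters for lifted objects. Recall that $S\cap\mathbb Z^d=\{0\}$, and that $S+\mathbb Z^d$ and $U+\mathbb Z^d$ are dense.

By Franks [Fr], there is a continuous surjection $h:\mathbb R^d\to\mathbb R^d$ such that $hf=Lh$ and $h-\mathrm{id}$ is $\mathbb Z^d$-periodic. Moreover $\sup|h-\mathrm{id}|$ is bounded in terms of $L$ and $\sup|f-L|$. Write $h=h^s+h^u$ according to $\mathbb R^d=S\oplus U$. Then $h^u$ is constant on stable leaves and $h^s$ is constant on unstable leaves.

Uniform properness has three consequences:

- Strong leaves are properly embedded.
- The relations $y\in W^s(x)$ and $y\in W^u(x)$ are closed in $\mathbb R^d\times\mathbb R^d$.
- The map $h$ is injective on each strong leaf, because points with the same image stay a bounded distance apart under all iterates.

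Hence $\dim E^s\le\dim S$ and $\dim E^u\le\dim U$. Replacing $f$ by $f^{-1}$ if necessary, **we assume**
$$\dim E^u=\dim U,\qquad \dim E^s=\dim S-1.$$

Fix a narrow cone field $\mathcal K$ about $E^s$. Fix an iterate $G$ of $f$ for which domination holds with a large factor in the Euclidean norm, and such that $DG^{-1}$ maps $\mathcal K$ into its interior and expands its vectors by at least $3$.

**Lemma 1.** *Let $\delta>0$ be small. Suppose that $y_j\ne y_j'$, that $|y_j-y_j'|\to0$, and that the angle between $y_j'-y_j$ and $E^{cu}(y_j)$ is bounded away from zero. Along a subsequence there are $n_j\to\infty$ such that:*

- *$|G^{-n}y_j-G^{-n}y_j'|\le\delta$ for $0\le n\le n_j$;*
- *the pairs $(G^{-n_j}y_j,G^{-n_j}y_j')$ converge, after integer translations, to a pair $z\neq z'$ on one stable leaf, with $z'-z\in\mathcal K(z)$.*

*Proof.* Uniformly, $G^{-1}y'-G^{-1}y=DG^{-1}(y)(y'-y)+o(|y'-y|)$. So, for large $j$, the chord enters $\mathcal K$ after boundedly many backward iterates. It then stays in $\mathcal K$ and at least doubles at each step until its length exceeds $\delta$. Let $n_j$ be the last time before this happens.

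A limit pair satisfies $z\ne z'$. All its forward chords have length at most $\delta$ and lie in $\mathcal K$. Take $z''\in W^s_{loc}(z)$ with $z'-z''\in E^{cu}(z)$. If $z''\ne z'$, the chords $G^nz'-G^nz''$ stay short and stay in a narrow cone about $E^{cu}$. By domination they become much longer than both $G^nz'-G^nz$ and $G^nz''-G^nz$. This contradicts the triangle inequality, so $z'=z''$. ∎

**Lemma 2.** *Let $\Pi$ be the quotient map by an $L$-invariant subspace of codimension $\dim E^s$. If $\Pi h$ is injective on every stable leaf, then the components of its level sets form an $f$-invariant, $\mathbb Z^d$-invariant foliation tangent to $E^{cu}$. Every point has a foliation chart that each level set meets in at most one plaque. The same holds with $s$ and $u$ exchanged.*

*Proof.* The equality $\Pi h(y)=\Pi h(y')$ is preserved by iteration, simultaneous integer translation and limits. By Lemma 1, chords of level sets approach $E^{cu}$ as their lengths tend to zero.

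Near a point $x$, use linear coordinates $(p,q)\in E^{cu}(x)\oplus E^s(x)$. By the chord property, $(p,q)\mapsto(p,\Pi h(p,q))$ is locally injective. By invariance of domain it is a local homeomorphism, which gives the charts. The plaques are continuous graphs whose short chords approach $E^{cu}$, so they are $C^1$ and tangent to $E^{cu}$. Invariance is clear. ∎

In particular, the level sets of $h^u$ are tangent to $E^{cs}$ and give an invariant foliation. We call them *cs-leaves*.

The restriction of $h^u$ to an unstable leaf is proper and injective, hence a homeomorphism onto $U$. For $v\in U$, let $T_vx$ be the point of $W^u(x)$ with
$$h(T_vx)=h(x)+v.$$
This defines an action of $U$. It is continuous because $h$ is proper and the unstable leaf relation is closed. It commutes with integer translations, and $fT_v=T_{Lv}f$. For every cs-leaf $P$ it gives a homeomorphism $P\times U\to\mathbb R^d$. Thus $P$ is contractible.

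Let $X$ be a continuous unit vector field on $\mathbb R^d$ spanning $E^c$. It is $2\mathbb Z^d$-periodic. A *center arc* is an integral curve of $X$, defined on a compact interval and contained in a cs-leaf. Its *increment* is $h(\text{end})-h(\text{start})\in S$. A *complete center curve* is such a curve defined on $\mathbb R$. By Peano's theorem, one passes through every point.

A stable leaf $W$ is a closed connected hypersurface of its cs-leaf $P$, which is simply connected. So $P\setminus W$ has two components $W^-$ and $W^+$, with $X$ pointing into $W^+$. **A center arc therefore meets $W$ at most once**, crossing from $W^-$ to $W^+$. In particular, no nontrivial center arc is closed.

Nearby points of a cs-leaf lie in one plaque. Transversality then gives:

(∗) For every $\varepsilon>0$ there is $\eta>0$ with the following property. If $y,y'$ lie in one cs-leaf and $|y-y'|<\eta$, then every center arc $c:[-\varepsilon,\varepsilon]\to\mathbb R^d$ with $c(0)=y$ crosses $W^s_\varepsilon(y')$.

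**Lemma 3.**

*(a) The length of a center arc $c$ is bounded in terms of $\operatorname{diam}h(c)$.*

*(b) Each $T_v$ maps center arcs to center arcs, up to increasing reparametrization.*

*(c) Given a center arc $c$ and $p\in\mathbb R^d$, there is a center arc starting in $h^{-1}(p)$, with the same increment, whose image under $h$ is the corresponding translate of $h(c)$.*

*Proof.* (a) Apply (∗) with $\varepsilon=1/4$. A sufficiently long arc in a ball of given radius has two points $c(i),c(j)$, at distinct interior integer times, that are closer than $\eta$. It then meets $W^s(c(j))$ twice, which is impossible.

(b) We first show that short chords of $T_vc$ approach $E^{cu}$. Otherwise Lemma 1 applies to points $y_j=T_vx_j$ and $y_j'=T_vx_j'$, where $x_j,x_j'$ bound subarcs $c_j\subset c$ of length tending to zero. The distances $|G^{-n}x_j-G^{-n}y_j|$ tend to zero as $n\to\infty$, uniformly in $j$, and likewise with primes. Hence, for large $j$, the endpoints of $G^{-n}c_j$ are at most $2\delta$ apart for all $n\le n_j$.

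Put $M=\sup\|DG^{-1}\|$. For small $\delta$, an arc tangent to $E^c$ of length at most $4M\delta$ is at most twice as long as its chord, and its chord is nearly parallel to $E^c$. By induction, $G^{-n}c_j$ has length at most $4\delta$ for all $n\le n_j$. So $z'-z$ is nearly parallel to $E^c$, contradicting $z'-z\in\mathcal K(z)$.

Since $T_vc$ also lies in a cs-leaf, its short chords approach $E^c$. It is therefore a $C^1$ arc tangent to $E^c$. The sets of $v$ for which its orientation agrees, or disagrees, with $X$ are disjoint. Both are closed, by (a) and the Arzelà–Ascoli theorem. Since $U$ is connected, the orientation always agrees.

(c) By (b) and periodicity, this holds for $p$ in a translate of the dense set $U+2\mathbb Z^d$. Pass to the limit using (a). ∎

Call $p\in\mathbb R^d$ *regular* if $h^{-1}(p)$ is a single point. The action $T$ shows that the set of regular points is invariant under translation by $U$.

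**Lemma 4.** *The fibers of $h$ are connected. The regular points of $S$ form a residual subset of $S$.*

*Proof.* Fix $p$. The fiber over $L^{-n}p$ lies in a ball of radius independent of $n$. Project this ball along unstable leaves to the cs-leaf containing the fiber. We obtain a connected compact set $B_n$ containing the fiber, with $h(B_n)-L^{-n}p$ in a fixed bounded subset of $S$. Then $f^nB_n\supset h^{-1}(p)$, and $h(f^nB_n)$ shrinks to $p$. Thus $h^{-1}(p)$ is a Hausdorff limit of connected compact sets, and is connected.

In $P=\{h^u=0\}$, choose countably many stable leaves $W_i$ with dense union. A nontrivial fiber in $P$ contains a nontrivial continuum inside a foliation box of the stable foliation of $P$. This continuum meets each leaf at most once. So it projects onto a nontrivial interval of the transversal, and meets some $W_i$. Hence the nonregular points of $S$ lie in $\bigcup_i h(W_i)$. Each $h(W_i)$ is closed, and has empty interior in $S$ by invariance of domain. ∎

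This allows **concatenation**. Given center arcs with increments $v_1,\dots,v_k$, choose $p$ so that all the points $p+v_1+\dots+v_i$, $0\le i\le k$, are regular. The translates given by Lemma 3(c) then join into one center arc. Since center arcs are never closed, we obtain:

(∗∗) A nonzero vector and its negative cannot both be increments of center arcs.

For a stable leaf $W$ in a cs-leaf $P$, put
$$\Sigma(W)=h^s(W),\qquad O_\pm(W)=\{p\in S:\ (h^s|_P)^{-1}(p)\subset W^\pm\}.$$

**Lemma 5.**

*(a) The sets $O_\pm$ are the two components of $S\setminus\Sigma$, and each has boundary $\Sigma$.*

*(b) If $v$ is the increment of a center arc, then $\overline{O_+}+v\subset\overline{O_+}$ and $\overline{O_-}-v\subset\overline{O_-}$.*

*(c) The conditions $p\in O_\pm(W^s(x))$ are open in $(x,p)$.*

*Proof.* (a) The set $\Sigma$ is a properly embedded topological hyperplane. By the Jordan–Brouwer theorem, its complement has two components, each with boundary $\Sigma$. The map $h^s|_P$ is proper and onto, with connected fibers. So $O_\pm$ are disjoint open sets with union $S\setminus\Sigma$. It remains to see that neither is empty.

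If $O_-=\emptyset$, then $h^s(W^-)\subset\Sigma$. Thus $(h^s|_W)^{-1}h^s$ is a proper retraction of the manifold $W\cup W^-$ onto its boundary $W$. This is impossible: in locally finite homology mod $2$, the fundamental class of $W$ is nonzero in $W$ and zero in $W\cup W^-$. The same argument applies to $O_+$.

(b) Let $p\in O_+$. By Lemma 3(c), a center arc in $P$ runs from the fiber over $p$ to the fiber over $p+v$. It stays in $W^+$, so $p+v\notin O_-$. Now take closures. The other inclusion is symmetric.

(c) Let $W=W^s(x)$ and $p\in O_+(W)$. Take a center arc $c$ crossing $W$ at $x$. Take a path $\gamma$ in $W^+$ from the end of $c$ to a point $y$ with $h^s(y)=p$. For $x'$ near $x$, put $v=h^u(x')-h^u(x)$.

By (∗), $T_vc$ crosses $W^s(x')$. Since the stable leaf relation is closed, $T_vγ$ misses $W^s(x')$, and a fixed ball about $p$ misses $\Sigma(W^s(x'))$. Hence $T_vy\in W^s(x')^+$, and that ball lies in $O_+(W^s(x'))$. The case of $O_-$ is symmetric. ∎

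Call a center arc *straight* if $h$ maps it onto the segment joining the images of its endpoints.

**Lemma 6.** *There is a unit eigenvector $e\in S$ of $L$ such that every $te$ with $t>0$ is the increment of a straight center arc.*

*Proof.* Let $\mathcal C$ be the set of increments of straight arcs. It is closed by Lemma 3(a). Taking subarcs and concatenating shows that it is a cone.

If $v,v'\in\mathcal C$, concatenate $n$ straight arcs of increment $v/n$ alternately with $n$ straight arcs of increment $v'/n$. A limit as $n\to\infty$ is a straight arc of increment $v+v'$. So $\mathcal C$ is convex. By (∗∗), it contains no line.

By Lemma 3(a), some center arc $c$ has nonzero increment. The arcs $f^nc$, oriented by $X$, have increments $v_n\ne0$, and $\operatorname{diam}h(f^nc)\to0$. Concatenate $\lfloor1/|v_n|\rfloor$ copies of $f^nc$. A subsequential limit is a straight arc with unit increment. Thus $\mathcal C\neq\{0\}$.

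Finally, $\mathcal C$ is invariant under $L$ or $-L$, according as $Df$ preserves or reverses the orientation of $E^c$. Brouwer's theorem, applied to a compact convex base of $\mathcal C$, gives the eigenvector. ∎

## 3. Proof of Theorem B

Fix $e$ as in Lemma 6. Call a stable leaf $W$ *crossed* if some line parallel to $e$ meets both $O_-(W)$ and $O_+(W)$. Let $R$ be the union of the leaves that are not crossed. It is invariant under $f$ and $\mathbb Z^d$, and it is closed by Lemma 5(c).

If $W\subset R$, then $\Sigma(W)$ is a union of lines parallel to $e$. Indeed, if such a line through $p\in\Sigma$ met $O_+$, so would a parallel line through a nearby point of $O_-$. The same holds with the signs exchanged.

Theorem B follows from the next proposition.

**Proposition 7.**

*(a) If $R=\emptyset$, then $f$ is dynamically coherent.*

*(b) Some leaf is crossed.*

*(c) If $R\ne\emptyset$, then $L$ is reducible and $f$ is not chain recurrent.*

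*Proof.* (a) By Lemma 5(c) and compactness, there are $\rho,\delta>0$ with the following property. For every leaf $W$ and every $z\in\Sigma(W)$, there are $p,q\in B(z,\rho)$ with
$$q-p\in\mathbb Re,\qquad B(p,\delta)\subset O_-,\qquad q\in O_+.$$

Suppose that some $\Sigma$ contains points $z$ and $z+te$ with $t>0$. By Lemma 5(b), the segment between them lies in $\overline{O_+}\cap\overline{O_-}=\Sigma$. Iterating backwards, we obtain leaves for which $\Sigma$ contains arbitrarily long segments parallel to $e$.

On such a segment take points $z_i=z_0+3i(\rho+\delta)e$, with corresponding $p_i,q_i$. Their projections to $S/\mathbb Re$ lie in a ball of radius $\rho$. If the segment is long enough, the projections of $q_i$ and $p_j$ are closer than $\delta$ for some $i<j$. Then $q_i+te\in B(p_j,\delta)\subset O_-$ for some $t>0$. This contradicts Lemma 5(b).

Therefore $h$, taken modulo $U\oplus\mathbb Re$, is injective on stable leaves. Lemma 2 gives an invariant foliation tangent to $E^{cu}$. We already have one tangent to $E^{cs}$.

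(b) Let $\Lambda$ be the union of the complete center curves $c$ such that $T_vc$ misses $R$ for every $v\in U$. This set is invariant under $f$, $\mathbb Z^d$ and all $T_v$, and it is disjoint from $R$.

Choose $p\in S$ such that all $p+ke$, $k\in\mathbb Z$, are regular. Concatenation gives a complete center curve $c$ through their preimages, in order. Suppose that $T_vc$ meets a stable leaf $W$. For large $k$, its points over $p+v\pm ke$ lie in $W^\pm$. These points are whole fibers of $h$, so $p\pm ke\in O_\pm(W)$. Thus $W$ is crossed. This proves (b), and also shows that $h^{-1}(p)\subset\Lambda$.

(c) The set $h(R)$ is closed, is $\mathbb Z^d$-invariant, and contains a line parallel to $e$. It omits the point $p$ above. So the closure of $\mathbb Re$ in $\mathbb T^d$ is a proper nontrivial invariant subtorus, and $L$ is reducible.

We next show that $\Lambda$ is closed. Let curves $c_j$ as in its definition converge to a complete center curve $c$. Suppose that $T_vc$ meets a leaf $W\subset R$. Choose $v_j\to v$ so that $T_{v_j}c_j$ lies in the cs-leaf of $W$. For large $j$ this curve has points on both sides of $W$, a contradiction.

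Let $x$ lie on a curve $c$ as in the definition of $\Lambda$, and let $x'$ be near $x$. By (∗), the curve $T_vc\subset\Lambda$ with $v=h^u(x')-h^u(x)$ meets the local stable leaf of $x'$. So the local stable leaves of points of $\Lambda$ cover a neighborhood of $\Lambda$. This neighborhood converges uniformly to $\Lambda$ under forward iteration.

Thus $\Lambda$ projects to a nonempty attractor different from $\mathbb T^d$. Since $\mathbb T^d$ is connected, $f$ is not chain recurrent. ∎

## 4. The construction

Let $L$ be as in Theorem A. In this section we prove statements 1 and 4.

### 4.1. Linear algebra

Every irreducible factor of the characteristic polynomial has constant term $\pm1$, so it has roots on both sides of the unit circle. There are therefore exactly two factors, counted with multiplicity, and each has one stable root. Call these real roots $a$ and $b$, with $|b|\le|a|$. Since $L^2|_S$ is not scalar, either $|b|<|a|$, or $a=b$ and $L|_S$ is a Jordan block.

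Let $e_1$ be an eigenvector for $a$, and let $V$ be the smallest rational subspace containing it. Then $V$ is invariant, and the minimal polynomial of $a$ annihilates $L|_V$. The eigenspace of $a$ is one-dimensional, so $V\cap S=\mathbb Re_1$.

Let $\pi:\mathbb T^d\to\mathbb T^m$ be the quotient by the subtorus defined by $V$, and let $B$ be the induced automorphism. It is irreducible and hyperbolic, and $b$ is its only stable eigenvalue.

Rescaling $e_1$ if necessary, complete it to a basis $e_1,e_2$ of $S$ with
$$Le_2=be_2+ke_1,\qquad k=\begin{cases}1&\text{if }ab>0,\\0&\text{if }ab<0.\end{cases}$$
Thus $e_2$ is not an eigenvector when $ab>0$. Write the $S$-component of a vector as $\xi e_1+\theta e_2$. The functional $\theta$ vanishes on $V+U$, and $\theta L=b\theta$.

Put $\bar e=\pi(e_2)$, and let $\partial$ be differentiation along $\bar e$ on $\mathbb T^m$. The linear flow along $\bar e$ is minimal because $B$ is irreducible. Also, **every smooth function of mean zero equals $\partial\varphi$ for some smooth $\varphi$.** Indeed, up to a fixed factor, $\langle n,\bar e\rangle$ is a nonzero algebraic integer with conjugates of size $O(|n|)$, for each $n\in\mathbb Z^m\setminus\{0\}$. Hence $|\langle n,\bar e\rangle|\ge C^{-1}|n|^{1-m}$, and Fourier series solve the equation.

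Fix $1<\mu<\nu$, with $\nu$ smaller than the modulus of every unstable eigenvalue of $L$.

### 4.2. The base map

If $ab>0$, let $Q=\{0\}\subset\mathbb T^m$. If $ab<0$, let $Q$ be a periodic orbit of $B$ of even minimal period. Such an orbit exists because the number of fixed points of $B^{2^j}$ tends to infinity.

**Lemma 8.** *There is a smooth $\psi:\mathbb T^m\to\mathbb R$ such that $g(y)=By+\psi(y)\bar e$ and $t=b+\partial\psi$ have the following properties.*

- *The function $t$ never vanishes and has the sign of $b$. In particular, $g$ is a diffeomorphism.*
- *The set $Q$ is a repelling periodic orbit of $g$. Near $Q$, the map $g$ is affine and $|t|=\mu$.*
- *For some $\kappa<1$, we have $|t|\le\kappa|a|$ outside a compact subset $K$ of the basin of repulsion $\Omega_0$ of $Q$.*

*Proof.* Choose a norm on the unstable space of $B$ with $|Bu|\ge\nu|u|$. About the points $q\in Q$, take small disjoint boxes $\{q+\theta\bar e+u:|\theta|,|u|\le r\}$. Let $0\le\chi(u)\le1$ be smooth, supported in $|u|<r$, and equal to $1$ for $|u|\le r/\nu$.

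For $\theta_0\ll r$, choose an odd smooth function $\gamma$ with $\gamma'>0$ such that:

- $\gamma(\theta)=\mu\theta$ near $0$, and $\gamma(\theta)>\theta$ on $(0,\theta_0]$;
- $\gamma'(\theta)\le|b|$ for $|\theta|\ge\theta_0$, and $\gamma(\theta)=|b|\theta$ for $|\theta|\ge r/2$.

Put $\psi_0=\operatorname{sgn}(b)\chi(u)(\gamma(\theta)-|b|\theta)$ in the boxes, and $\psi_0=0$ elsewhere. In the boxes,
$$b+\partial\psi_0=\operatorname{sgn}(b)\big((1-\chi)|b|+\chi\gamma'\big).$$
So $b+\partial\psi_0$ has the sign of $b$ everywhere. Its modulus is at most $|b|$ outside the union $K$ of the sets $\{|\theta|\le\theta_0,\ |u|\le r\}$. On $K$, the inverse of $B+\psi_0\bar e$ is
$$(\theta,u)\mapsto(\operatorname{sgn}(b)\gamma^{-1}(\theta),B^{-1}u),$$
with values in the preceding box. Hence $K$ lies in the basin of $Q$.

By §4.1 there is a smooth $\psi_1$ with $\partial\psi_1=-1$ outside $K$. Modify it inside $K$ so that it vanishes near $Q$. Set $\psi=\psi_0+\varepsilon\operatorname{sgn}(b)\psi_1$. For small $\varepsilon>0$, the sign of $t$ is unchanged and the compact set $K$ remains in the basin. Outside $K$ we have $|t|\le|b|-\varepsilon<|a|$.

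Finally, the lift of $g$ maps each line parallel to $\bar e$ diffeomorphically onto its image under $B$. So $g$ is a diffeomorphism. ∎

The basin $\Omega_0$ is the disjoint union of the open unstable manifolds $\Omega_q$, $q\in Q$.

### 4.3. The diffeomorphism and its splitting

If $ab>0$, put $w=1$ and $\varphi=0$.

If $ab<0$, assign alternating signs to the points of the orbit $Q$. Let $w$ be a sum of equal smooth bumps with these signs, the bump at $q$ being supported in $\Omega_q$, with $|w|\ge1$ near $Q$. Then $w$ has mean zero. Choose $\varphi$ with $\partial\varphi=w$.

In both cases, define
$$F(z)=Lz+\varphi(\pi z)e_1+\psi(\pi z)e_2.$$
This map covers $g$ and is an affine isomorphism between fibers, so it is a diffeomorphism. Multiplying $\varphi$ and $\psi$ by a parameter in $[0,1]$ gives an isotopy to $L$. The constant bundle $S$ is invariant, and in the basis $e_1,e_2$,
$$DF(z)|_S=\begin{pmatrix}a&w(y)\\0&t(y)\end{pmatrix},\qquad y=\pi z.$$

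Choose a union $N_0\subset\Omega_0$ of small open boxes about $Q$, with $g^{-1}(\overline{N_0})\subset N_0$ and $|w|\ge1$ on $N_0$. For $n\in\mathbb Z$, define $t_n$ by $Dg^n(y)\bar e=t_n(y)\bar e$. An orbit starting outside $g^{-1}N_0$ stays outside $K$ after boundedly many steps. Hence
$$|t_n(y)|\le C\kappa^n|a|^n\qquad(n\ge0,\ y\notin g^{-1}N_0).\tag{1}$$

Define
$$\alpha^s(y)=-\sum_{n\ge0}\frac{w(g^ny)\,t_n(y)}{a^{n+1}}\quad(y\notin Q),\qquad
\alpha^c(y)=\sum_{n<0}\frac{w(g^ny)\,t_n(y)}{a^{n+1}}\quad(y\in\Omega_0).$$
The first series converges locally uniformly by (1). The second does so because $|t|=\mu>|a|$ near $Q$. Both functions satisfy
$$t(y)\alpha(gy)=a\alpha(y)+w(y),$$
which says that the line spanned by $\alpha e_1+e_2$ is invariant.

By the choice of $w$, for $y\in\Omega_q$ all nonzero terms $w(g^ny)t_n(y)a^{-n-1}$, $n\in\mathbb Z$, have one sign, which depends only on $q$. This has three consequences.

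- We have $\alpha^c\ne\alpha^s$ on $\Omega_0\setminus Q$, since the terms with $n\ll0$ are nonzero.
- As $y\to q\in Q$, the function $\alpha^s(y)$ has constant sign and $|\alpha^s(y)|\to\infty$. Indeed, the terms are continuous, and at $y=q$ their moduli tend to infinity as $n\to+\infty$.
- As $y\in\Omega_0$ approaches $\mathbb T^m\setminus\Omega_0$, we have $|\alpha^c(y)|\to\infty$. Indeed, the first $n\geq 0$ with $g^{-n}y\in N_0$ tends to infinity. By (1) at $g^{-n}y$, the term of index $-n$ has modulus at least $C^{-1}\kappa^{-n}$.

Therefore
$$E^s=\begin{cases}\mathbb R(\alpha^se_1+e_2)&y\notin Q,\\ \mathbb Re_1&y\in Q,\end{cases}\qquad
E^c=\begin{cases}\mathbb R(\alpha^ce_1+e_2)&y\in\Omega_0,\\ \mathbb Re_1&y\notin\Omega_0\end{cases}$$
define a continuous invariant splitting of $S$.

An ergodic measure of $g$ is supported on $Q$ or on $\mathbb T^m\setminus\Omega_0$. On $Q$, the exponents of $E^s$ and $E^c$ are $\log|a|$ and $\log\mu$. In the other case they are $\int\log|t|\le\log(\kappa|a|)$ and $\log|a|$.

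If a continuous function has negative integral for every invariant probability measure, then its long Birkhoff averages are uniformly negative. It follows that $E^s$ is uniformly contracted and dominated by $E^c$, and that
$$\|DF^n|_S\|\le C\mu_1^n\quad(n\geq 0)\qquad\text{for some }\mu_1\in(\mu,\nu).\tag{2}$$
On $\mathbb R^d/S$, the map $DF^n$ acts as $L^n$ and expands by at least $C^{-1}\nu^n$. The graph transform gives an invariant expanding complement $E^u$ that dominates $S$. Thus $F$ is partially hyperbolic, and so are all $C^1$-nearby maps.

### 4.4. The strong foliations

**Unstable leaves.** For $f$ near $F$, the bundle $E^u$ is transverse to $S$. The projection of a lifted unstable leaf to $U$ is a local diffeomorphism with bounded inverse derivative. By completeness it is a covering. Hence the leaves are uniformly Lipschitz graphs over $U$, and the foliation is quasi-isometric.

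**Stable leaves when $ab>0$.** Here $\alpha^s$ always has the sign of $-a$. So the functional $\theta-\operatorname{sgn}(a)\xi$ does not vanish on $E^s$. This persists for $f$ near $F$. The functional then changes at a definite rate along each stable leaf, which proves quasi-isometry.

**Stable leaves of $F$ when $ab<0$.** Here $|b|<|a|$. The leaves over $Q$ are straight lines. The others avoid $\pi^{-1}Q$ and solve $d\xi/d\theta=\alpha^s$.

For a compact segment $I\subset\mathbb T^m\setminus Q$ parallel to $\bar e$, let $|I|$ be its length in the parameter $\theta$. Put
$$D(I)=\int_I|\alpha^s|\,d\theta-\Big|\int_I\alpha^s\,d\theta\Big|.$$
Quasi-isometry follows from the estimate $D(I)\le C(1+|I|)$, which we now prove.

First, $D$ is bounded on segments of length at most any given $r$. Indeed, the lines parallel to $\bar e$ through the points of $Q$ are distinct and not closed. So we can choose boxes about $Q$ so small that such a segment meets their union in a connected set. In each box $\alpha^s$ has one sign, and outside the boxes it is bounded.

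For general $I$, take the least $N\ge0$ with $|b|^N|I|\le1$. Since $\psi$ is bounded, $|g^nI|\le|b|^n|I|+C$. Split the series for $\alpha^s$ at $N$. Its tail is $a^{-N}t_N\cdot(\alpha^s\circ g^N)$. A change of variables gives
$$D(I)\le C\sum_{n=0}^{N-1}|a|^{-n}|g^nI|+|a|^{-N}D(g^NI)\le C|I|+C|a|^{-N}\le C(1+|I|),$$
as required.

**Uniform properness near $F$.** On a neighborhood of $F$, let $K_0$ bound $|h-\mathrm{id}|$ and let $M\ge2$ bound $\|Df^{-1}\|$. Write $d_s$ for the distance along stable leaves. Choose $\ell$ so that, for $F$, the inequality $d_s(x,y)\ge\ell$ implies $|x-y|>2K_0+2$.

Compact pieces of stable leaves depend continuously on $f$ [HPS]. So for $f$ near $F$,
$$\ell\le d_s(x,y)\le M\ell\quad\Longrightarrow\quad|h(x)-h(y)|\ge1.$$
If $d_s(x,y)\ge M^{n+1}\ell$, some iterate $n'\ge n$ of the pair is in this range. Then $|h(x)-h(y)|\ge\|L^{n'}|_S\|^{-1}$, which tends to infinity with $n$. This proves uniform properness.

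## 5. Robust non-integrability

We now prove statements 2 and 3 of Theorem A. By §4.4, Section 2 applies to every $f$ near $F$.

Put $N=\pi^{-1}N_0$. For $f$ near $F$ we have $f^{-1}(\overline N)\subset N$. Define
$$\Omega=\bigcup_{n\ge0}f^n(N),\qquad\tau=\theta\circ h.$$
The set $\Omega$ is open, invariant and contains $\overline N$. The function $\tau$ satisfies $\tau f=b\tau$.

**Lemma 9.** *For $f$ sufficiently $C^1$-close to $F$:*

*(a) Every $C^1$ curve with derivative in $E^{cs}$ lies in a cs-leaf.*

*(b) Some iterate of $Df$ has norm less than $1/2$ on $E^{cs}$ at all points outside $\Omega$.*

*(c) The function $\tau$ is locally constant on $\Omega$, and $h$ is constant on every center arc in $\Omega$.*

*(d) The set $N$ contains a periodic point, and every sufficiently long stable arc meets $N$.*

*(e) The function $\tau$ is nonconstant on some stable leaf.*

*Proof.* (a) Estimate (2) persists for $E^{cs}$, with a rate still smaller than $\nu$. For points $x,y$ on the curve, $L^n(h(x)-h(y))$ therefore grows more slowly than $\nu^n$. Hence $h^u(x)=h^u(y)$.

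(b) For $F$, this follows from the exponents computed in §4.3. For nearby $f$, the set $\bigcap_{n\geq 0} f^n(\mathbb T^d\setminus N)$ lies in a small neighborhood of the corresponding set for $F$. The bundles also vary continuously with $f$.

(c) If $Y\subset\Omega$ is compact and connected, then $f^{-n}Y$ lies in one component of the lift of $N$ for each large $n$. The oscillation of $\theta$, and hence of $\tau$, is uniformly bounded on these components. So $|b|^{-n}\operatorname{osc}_Y\tau$ is bounded, and $\tau$ is constant on $Y$.

Some iterate of $DF^{-1}$ contracts $E^c$ on $\overline N$, and this persists. So the backward iterates of a center arc in $\Omega$ have bounded length. Differences of values of $h$ on this arc lie in $S$ and stay bounded under $L^{-n}$. They therefore vanish.

(d) The return map of $F$ to a fiber over $Q$ is affine and hyperbolic, so it has a fixed point. This is a hyperbolic periodic point of $F$, and it persists.

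Outside $N_0$ the slope $\alpha^s$ is bounded. So a long stable arc of $F$ avoiding $N$ would project to a long segment parallel to $\bar e$ avoiding $N_0$. Minimality of the linear flow excludes this. The conclusion persists by continuity of compact stable arcs.

(e) A line parallel to $\bar e$ that avoids $Q$ is covered by a stable leaf of $F$ on which $\theta$ is unbounded. Now use the continuity of compact stable arcs and the uniform bound on $h-\mathrm{id}$. ∎

Call the direction $e_1$ *vertical*. The next proposition is the main step.

**Proposition 10.** *The function $\tau$ is constant on every center arc. The map $h$ sends every complete center curve monotonically onto a vertical line.*

*Proof.* Suppose that $\tau$ increases by $\Delta>0$ from the start to the end of a center arc $c$. If it decreases, change the signs of $e_2,\theta,\tau$ in what follows.

For $0\le r\le\Delta$, let $v(r)$ be the increment of $c$ up to the first time at which $\tau$ has increased by $r$. Then $v$ is bounded and $\theta(v(r))=r$. For $r<r'$, the vector $v(r')-v(r)$ is the increment of a center arc.

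By Lemma 9(e), there is a compact arc $I$ in a stable leaf $W$ with $\tau(I)=[r_0,r_0+\Delta']$ and $0<\Delta'\le\Delta$. For $0\le r\le\Delta'$, let $j(r)$ be the supremum of the lengths of vertical segments in $h^s(I)\cap\{\theta=r_0+r\}$. We show that $\sum_rj(r)$ is both finite and infinite.

*The sum is finite.* Translate each vertical segment at level $r_0+r$ by $-v(r)$. All the translates lie in a bounded part of the line $\theta=r_0$ in $S$. It suffices to show that translates from different levels have disjoint interiors.

Otherwise there are $r<r'$ and a nontrivial vertical segment $\sigma$ such that $\sigma+v(r)$ and $\sigma+v(r')$ both lie in $\Sigma(W)$. By Lemma 5(b),
$$\sigma+v(r'')\subset\overline{O_+}\cap\overline{O_-}=\Sigma(W)\qquad\text{for all }r''\in[r,r'].$$
These are uncountably many disjoint nontrivial arcs. This is impossible, because $\Sigma(W)$ is homeomorphic to $\mathbb R$.

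*The sum is infinite.* Choose $\varepsilon>0$ so that the closed $\varepsilon$-neighborhood of $\overline N$ lies in $\Omega$. By Lemma 9(d), there is $T>0$ such that any stable arc whose image under $\tau$ has length at least $T$ contains a subarc of length $\varepsilon$ in $\Omega$.

By Lemma 9(c), $h^s$ maps this subarc onto a vertical segment. By compactness and the injectivity of $h$ on stable leaves, the length of that segment is at least a constant $c_0>0$.

The interval $\tau(f^{-n}I)$ has length $|b|^{-n}\Delta'$. For large $n$ it contains at least $c_1|b|^{-n}$ disjoint closed intervals of length $T$, with $c_1>0$ independent of $n$. Each is the image of a subarc. So $h^s(f^{-n}I)$ contains vertical segments of length at least $c_0$ at that many distinct levels. Apply $L^n$, which multiplies vertical lengths by $|a|^n\ge|b|^n$. We get
$$\#\{r:\ j(r)\ge c_0|b|^n\}\ge c_1|b|^{-n}\qquad\text{for all large }n.$$
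A summable nonnegative family satisfies $\delta\cdot\#\{r:j(r)\ge\delta\}\to0$ as $\delta\to0$. Hence the sum is infinite.

This contradiction shows that $h$ maps every center curve into a vertical line. It does so monotonically by (∗∗), since otherwise two subarcs would have opposite nonzero increments. By Lemma 3(a), both ends of a complete center curve have unbounded image. So the image is the whole line. ∎

**Proposition 11.** *There are a nontrivial stable arc $J\subset\mathbb R^d$ and a finite set $Z\subset\mathbb R^d$ such that every complete center curve meeting $J$ passes through $Z$.*

*Proof.* Let $z_0\in\Omega$ be a lift of a periodic point. Let $J\subset\Omega$ be a stable arc through $z_0$, and let $P$ be its cs-leaf. Put
$$Y=h^{-1}(h(z_0)),\qquad Z=Y\setminus\Omega.$$

By Lemma 9(c), $h(J)$ lies in the vertical line through $h(z_0)$. By Proposition 10, a complete center curve meeting $J$ also meets $Y$, and there is a last time at which it does so. By Lemma 9(c), the point at that time is not in $\Omega$. So it lies in $Z$.

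Let $H$ be the lift of a positive iterate of $f$ that fixes $z_0$. It preserves $P$ and maps the compact set $Z$ onto itself. By Lemma 9(b), we may replace $H$ by an iterate so that $\|DH|_{TP}\|\le1/2$ on a $\delta$-neighborhood of $Z$ in $P$.

Cover $Z$ by finitely many $\delta$-balls of $P$ centered in $Z$. Applying $H^n$ shows that the same number of balls of radius $2^{-n}\delta$ cover $Z$, for every $n$. Hence $Z$ is finite. ∎

*Proof of statement 2.* By Lemma 9(a), the lifted leaves of a foliation tangent to $E^c$ would partition $P$ into complete center curves. A foliation tangent to $E^{cu}$ would give such a partition too, by the components of the intersections of its leaves with $P$.

Each of these curves meets $J$ at most once. So infinitely many disjoint curves would pass through the finite set $Z$, which is absurd. ∎

*Proof of statement 3.* Let $M$ be a compact connected submanifold without boundary, and let $\widetilde M$ be a component of its lift.

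Suppose that $M$ is tangent to $E^c$ or $E^{cs}$. By Lemma 9(a), $\widetilde M$ lies in a cs-leaf. Its stabilizer in $\mathbb Z^d$ then lies in $S\cap\mathbb Z^d=\{0\}$, so $\widetilde M$ is compact. But it contains a complete center curve, contradicting Lemma 3(a).

Suppose that $M$ is tangent to $E^{cu}$. By unique integrability of $E^u$, it is saturated by unstable leaves. For a cs-leaf $P$, the action $T$ identifies $\widetilde M$ with $(\widetilde M\cap P)\times U$. So $\widetilde M\cap P$ is a single center curve. By Proposition 10, $\tau$ is constant on $\widetilde M$.

Thus $\theta$ takes only countably many values on $h(\widetilde M)+\mathbb Z^d$. This set is closed, because $M$ is compact, and it contains a translate of the dense set $U+\mathbb Z^d$. So it equals $\mathbb R^d$, a contradiction. ∎

Theorem A is proved.

## 6. Proof of Theorem C

If $L\in GL(4,\mathbb Z)$ is hyperbolic and reducible, its characteristic polynomial is a product of two irreducible quadratics, and $\dim S=2$. Theorem A gives the example when $L^2|_S$ is not scalar. Theorem B excludes irreducible $L$.

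It remains to exclude a reducible $L$ with $L^2|_S=\lambda\,\mathrm{id}$. The minimal polynomial of $\lambda$, evaluated at $L^2$, is a rational matrix vanishing on $S$. It is therefore zero, and $L^2|_U=\lambda^{-1}\mathrm{id}$. So the hypothesis is unchanged by inversion, and we may use the normalization of Section 2. It gives $\dim E^s=1$.

Suppose that $f$ is incoherent and has quasi-isometric strong foliations. For nonzero $v\in S$, put
$$R_v=\{x:\ h(W^s(x))\subset h(x)+\mathbb Rv\}.$$
This set is closed, $\mathbb Z^d$-invariant and saturated by stable leaves. The inclusion in its definition is an equality, since $h$ is proper and injective on stable leaves.

By Proposition 7, there are both an uncrossed leaf and a crossed leaf $W$. The first shows that $R_e\ne\emptyset$. The curve $\Sigma=\Sigma(W)$ is not a line parallel to $e$.

For $x,y\in W$ we have
$$\lambda^n|f^{-2n}x-f^{-2n}y|\longrightarrow|h(x)-h(y)|.$$
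Let $x_0,\dots,x_k$ be points in order on $W$. Apply quasi-isometry to their images under $f^{-2n}$, multiply by $\lambda^n$, and let $n\to\infty$. We obtain
$$\sum_i|h(x_{i+1})-h(x_i)|\le C|h(x_k)-h(x_0)|.$$
Thus each subarc of $\Sigma$ has length at most $C$ times its chord. In particular, at some point $h^s(x)$ the arclength parametrization of $\Sigma$ has a nonzero derivative $e'$ not parallel to $e$.

By differentiability and the chord bound, bounded parts of the curves
$$\lambda^{-n}(\Sigma-h^s(x))=h(W^s(f^{-2n}x))-h(f^{-2n}x)$$
converge into $\mathbb Re'$. Any accumulation point of $f^{-2n}x$ modulo $\mathbb Z^d$ therefore belongs to $R_{e'}$.

In $\mathbb T^4$, the compact sets $h(R_e)$ and $h(R_{e'})$ contain cosets of the closures of $\mathbb Re$ and $\mathbb Re'$. The sum of these two subtori contains the image of $S$, so it is $\mathbb T^4$. Hence the cosets intersect.

We obtain two distinct stable leaves $W_1,W_2$ in one cs-leaf such that $\Sigma(W_1)$ and $\Sigma(W_2)$ are transverse lines. By Lemma 5(a), $\Sigma(W_2)$ meets both $O_-(W_1)$ and $O_+(W_1)$. So $W_2$ has points on both sides of $W_1$, and must meet it. This is impossible for distinct leaves. ∎
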